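\documentclass[12pt]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{times}

\newtheorem{Def}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Rem}{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title{Smooth subdivision schemes for arbitrary meshes exist exactly up to dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  We determine the dimensions $d$ in which a stationary, local, linear
  subdivision scheme, with weights given by the connectivity alone, can
  be smooth on every unstructured mesh. For surfaces such schemes are
  classical, while for volumes the extraordinary vertices have been the
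  obstacle. For $d\le4$ we extend tensor product B-spline and
  interpolatory schemes of any class $C^r$ to all meshes, with regular
  and injective characteristic maps at all types of vertices. For
  $d\ge5$ not even $C^1$ is possible. The construction rests on a Taylor
  formula in which the monomials are replaced by non-polynomial
  functions that the scheme reproduces.
\end{abstract}

\section{Introduction}
Subdivision turns data on a coarse mesh into a function by repeating a
local refinement rule. Its main advantage over tensor product splines is
that the mesh may have any connectivity. For surfaces, smoothness at the
extraordinary vertices is well understood: it is governed by the
\emph{characteristic map} of Reif \cite{reif95}, which is regular and
injective at all valences for the standard schemes
\cite{peters08,zorin00}.

Volumetric schemes, which are needed for deformations and in
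isogeometric analysis, go back to MacCracken and Joy
\cite{maccracken96}. Smoothness along extraordinary edges was analyzed
for hexahedral meshes in \cite{bajaj02} and for tetrahedral meshes in
\cite{schaefer04}, but these works give no proof at extraordinary
vertices. The type of such a vertex is an arbitrary triangulation of the
$2$-sphere, and extraordinary edges run into it, so the singularity is
not isolated. Reif and Sabin \cite{reif19} count volumetric subdivision
among the open challenges of the field. More recently, Peters
\cite{peters20} built refinable trivariate $C^1$ splines from singular
parametrizations, with eight functions per cell, and Dietz
\cite{dietz25} constructed volumetric subdivision matrices with a
suitable subdominant spectrum. To our knowledge, no scheme has been
proved to have regular and injective characteristic maps for all vertex
types, and it has been open whether any stationary scheme is $C^1$ on
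all hexahedral meshes.

We answer this existence question in every dimension. For $d\le 4$ and
every $r$ there is a stationary scheme that is $C^r$ on all cubical
meshes of dimension $d$. On regular parts of the mesh it is a prescribed
tensor product scheme, for instance the tricubic B-spline scheme, and it
can also be chosen interpolatory. The size of the special stencils
depends on the vertex type. For $d\ge5$ there is a mesh on which no
scheme is $C^1$.

The analytic idea is taken from Cotronei, Moosm\"uller, Sauer and
Sissouno \cite{cotronei19}. To estimate the prediction error of a scheme
that reproduces exponentials, they subtract a Taylor approximant built
from the reproduced non-polynomial functions, and then use locality and
uniform bounds for the basic limit functions. In our setting the
characteristic maps of the edges play the role of the exponentials. The
resulting estimate shows that samples of a self-similar chart at a
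vertex are almost an eigenvector of the scheme. A correction of finite
rank then produces an exact eigenvector whose limit is still a chart.

Two further ideas are borrowed. Local models are found by smoothing
links and coning, as in Thurston \cite[Section~3.10]{thurston97} and in
Lange's equivariant smoothing of piecewise linear manifolds of dimension
at most four \cite{lange18}. The threshold four has its origin there.
Smoothness beyond $C^1$ is obtained by suppressing the eigenvalues below
the subdominant one, as Prautzsch and Umlauf \cite{prautzsch98} did for
surfaces. Fitting a polynomial in characteristic coordinates is also
familiar from that case \cite{levin06}.

Sections~\ref{sec:prelim} and \ref{sec:cones} reduce the problem to
rules on cones. Section~\ref{sec:taylor} contains the Taylor estimate,
which is used in Section~\ref{sec:char} to construct the characteristic
maps. The two main theorems are proved in Section~\ref{sec:main}.

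\section{Preliminaries and first results}\label{sec:prelim}
We write $I=[0,1]$, and $\|\cdot\|$ for the Euclidean norm and the
associated operator norm. Throughout, $r\ge1$ is a fixed integer.

\subsection{Meshes and cones}
A \emph{sphere} is a finite simplicial complex $L$ which is a piecewise
linear sphere. The empty sphere, of dimension $-1$, is allowed. The link
of a vertex $a$ in $L$ is again a sphere and is denoted by $L_a$.

A \emph{$d$-mesh} $X$ is a cubical complex with bounded vertex degrees
whose vertex links are spheres of dimension $d-1$. Its cells are unit
cubes, and two cells meet in a common face or not at all. A $3$-mesh is
thus a hexahedral mesh without boundary. Simplicial meshes are included
by splitting each $d$-simplex into $d+1$ cubes.

We use the path metric $\dist$ induced by the maximum norm on the cells.
The closed ball of integer radius $R$ around a vertex is then the usual
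$R$-ring. Halving all cells $n$ times gives a mesh with vertex set
$V_n\subset X$. Functions on $V_n$ are called \emph{data at level $n$}.
An estimate $o(2^{-n})$ \emph{on} an open set $W$ is meant uniformly on
$V_n\cap K$ for each compact $K\subset W$.

The \emph{cone} over a sphere $L$ of dimension $k-1$ is
$$
C(L)=\left\{x=(x_a)_{a \text{ vertex of } L} :\ x_a\ge0,\
\{a:x_a>0\}\in L\right\},\qquad |x|=\max_a x_a .
$$
The integer lattice divides it into unit cubes and makes it a $k$-mesh
with $V_n=2^{-n}V_0$. In any mesh, the open star of a vertex with link
$L$ is a copy of $\{x\in C(L):|x|<1\}$. For joins we have
$C(L*L')=C(L)\times C(L')$, and $C(S^0)=\RR$. The open sets
$$
U_a=\{x\in C(L):x_a>0\}=C(L_a)\times(0,\infty)\subset C(L_a*S^0)
$$
cover $C(L)\setminus\{0\}$.

Two vertices form a \emph{suspension pair} if $L=L'*S^0$, with $S^0$
consisting of these two. Each of them is then adjacent to all vertices
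except its partner, so distinct pairs are disjoint. Splitting off all
pairs gives
$$
L=L^\circ*S^0*\dots*S^0,\qquad C(L)=C(L^\circ)\times\RR^j,
$$
where the sphere $L^\circ$ has no suspension pair. We call such a sphere
a \emph{core}, and $L^\circ$ the core of $L$. Every automorphism of $L$
is the product of an automorphism of $L^\circ$ and a signed permutation
of $\RR^j$. Up to isomorphism, only finitely many cores occur at the
vertices of a mesh and of all its refinements, namely the cores of the
links of its faces.

\subsection{Subdivision schemes and regularity}
\begin{Def}
  A \emph{stationary scheme} in dimension $d$ assigns to every $d$-mesh
  a linear map $S:\RR^{V_0}\to\RR^{V_1}$ which preserves constants,
  commutes with isomorphisms of meshes, and is local in the following
  sense. For each bound on the vertex degrees there is $\rho$ such that
  the row of $S$ at $w\in V_1$ is supported in the ball of radius $\rho$
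  around $w$ and is determined by the mesh in this ball.
\end{Def}

\noindent
The same assignment, applied to the refined meshes, maps data at level
$n$ to data at level $n+1$. We denote all these maps by $S$. A
continuous function $f^\infty$ is the \emph{limit function} of data $f$
at some level if $S^nf-f^\infty\to0$ locally uniformly.

\begin{Def}\label{def:regular}
  A scheme is \emph{$C^r$-regular} on $X$ if all data have limit
  functions and $X$ carries a structure of $C^r$ manifold, compatible
  with its topology, such that all limit functions are $C^r$ and every
  point has a chart whose $d$ components are limit functions.
\end{Def}

\noindent
The last requirement excludes degenerate schemes. For surfaces it is
what a regular and injective characteristic map provides.

On regular parts of a mesh we use a univariate scheme
$$
(Bf)(i/2)=\sum_{j\in\ZZ}\beta_{i-2j}f(j),\qquad
\beta_{-i}=\beta_i,\qquad \beta_i=0\ \text{ for } |i|>2\nu,
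$$
with an integer $\nu\ge1$. We assume that $B$ reproduces the samples of
affine functions, and that for every $f:\ZZ\to\RR$ there is
$F\in C^r(\RR)$ with
\begin{equation}\label{eq:B}
  B^nf=F+o(2^{-n})\quad\text{on }\RR .
\end{equation}
This holds for the B-spline schemes of odd degree $r+1\ge3$, where the
error is $O(4^{-n})$. It also holds for symmetric interpolatory $C^r$
schemes, such as those of Deslauriers and Dubuc \cite{deslauriers89} of
sufficiently high order, where the error is zero.

\subsection{Finite group actions}
We use three results from topology, in which $G$ is a finite group.
\begin{itemize}
\item[(T1)] A closed $C^1$ manifold with a $C^1$ action of $G$ is
  equivariantly $C^1$ diffeomorphic to a smooth manifold with a smooth
  action \cite{palais70}.
\item[(T2)] A smooth $G$-manifold homeomorphic to $S^n$, $1\le n\le3$,
  is equivariantly diffeomorphic to the unit sphere of an orthogonal
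  representation. This is classical for $n\le2$. For $n=3$ it follows
  from the uniqueness of the smooth structure \cite{munkres60} and the
  theorem of Dinkelbach and Leeb \cite{dinkelbach09}.
\item[(T3)] There is a diffeomorphism of $S^4$ of finite order whose
  fixed point set is a $2$-sphere $K$ with $\pi_1(S^4\setminus K)$
  non-abelian \cite{giffen66,gordon74}. It is simplicial with respect to
  some smooth triangulation \cite{illman78}.
\end{itemize}
We also need Ehresmann's fibration theorem in an equivariant $C^1$ form,
and recall the argument.

\begin{lem}\label{lem:ehresmann}
  Let $M$ be a compact $C^1$ manifold with a $C^1$ action of $G$, and
  let $s:M\to I$ be an invariant $C^1$ submersion with fibres $M_t$ and
  $\partial M=M_0\cup M_1$. Then there is an equivariant map
  $h:M\to M_0$, equal to the identity on $M_0$, such that
  $(h,s):M\to M_0\times I$ is a $C^1$ diffeomorphism.
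\end{lem}

\begin{proof}
  Fix $t\in I$. By (T1) there is an equivariant $C^1$ diffeomorphism $e$
  of $M_t$ onto a smooth invariant submanifold $Y$ of an orthogonal
  representation. Indeed, any smooth embedding $\iota$ gives the
  equivariant embedding $x\mapsto(\iota(\gamma x))_{\gamma\in G}$.
  Extend $e$ to an equivariant $C^1$ map on $M$ by a partition of unity
  and averaging, and let $\pi$ be the nearest point projection onto $Y$.
  The map $(\pi\circ e,s)$ is injective on $M_t$ and a local
  diffeomorphism at each point of $M_t$. By compactness it trivializes
  $M$ over an interval around $t$.

  Finitely many such intervals cover $I$. On an overlap, two
  trivializations differ by a $C^1$ family of equivariant
  diffeomorphisms. After reparametrizing this family so that it becomes
  constant near the right end of the overlap, we can use it to continue
  the left trivialization over the right interval.
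\end{proof}

\section{Schemes defined by rules on cones}\label{sec:cones}
For one core $L$ in each isomorphism class with $\dim C(L)\le4$ we shall
choose an integer $R_L\ge\nu$ and a matrix
$Q_L:\RR^{V_0}\to\RR^{V_1}$ on $C(L)$. This matrix will commute with
$\Aut L$, and its nonzero rows and columns will belong to points with
$|x|\le R_L$. For the empty core, whose cone is a point, we take $Q_L=1$
and $R_L=\nu$.

These choices determine an operator on every mesh $X$ of dimension at
most four. Let $v$ be a vertex whose link has core $L$. We call $v$
\emph{admissible} if the ball of radius $R_L$ around $v$ is isomorphic
to $\{|x|\le R_L\}\subset C(L)\times\RR^j$, with $v$ corresponding to
$0$. In that case we use these coordinates to set
$$
(Q_vf)(y,t)=\bigl(Q_Lf(\cdot,0)\bigr)(y)\,
\beta_{2t_1}\cdots\beta_{2t_j},
$$
and $Q_vf=0$ outside the ball. For all other vertices, $Q_v=0$.

The choice of the isomorphism does not matter. An automorphism of the
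ball that fixes $0$ is determined by its action on the cells at $0$,
since this action propagates across facets. It therefore comes from an
element of $\Aut L$ and a signed permutation of $\RR^j$, and these leave
$Q_v$ unchanged. We define
\begin{equation}\label{eq:S}
  S=S_X=\sum_{v\in V_0}Q_v .
\end{equation}
On a coarse mesh this operator may fail to preserve constants. We repair
this in Section~\ref{sec:main}.

Let $R$ be the largest radius $R_L$ for the cores occurring in $X$ and
its refinements. The row of $S$ at $w$ involves only vertices within
distance $2R$, and it is determined by the mesh within distance $2R+1$.
In particular, the absolute row sums are bounded, and data at level $n$
influence later levels only within distance $4R\,2^{-n}$. If open
subsets of two meshes are identified cell by cell, then the two
operators have the same rows on every compact subset, from some level
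on. We refer to these facts as \emph{locality}.

\begin{lem}\label{lem:product}
  We have $S_{X\times\RR}=S_X\otimes B$.
\end{lem}

\begin{proof}
  The links of $v$ and of $(v,i)$ have the same core. Once we know that
  $(v,i)$ is admissible exactly when $v$ is, the definition gives
  $\sum_iQ_{(v,i)}=Q_v\otimes B$.

  The ball around $(v,i)$ is the product of the ball around $v$ and an
  interval, which gives one implication. Conversely, the ball around $v$
  is isomorphic to the complex of midcubes dual to the parallel class of
  the edge from $(v,i)$ to $(v,i+1)$. This edge belongs to a suspension
  pair, so an isomorphism with the ball in $C(L)\times\RR^{j+1}$ maps it
  to a coordinate edge of $\RR^{j+1}$. The complex dual to that edge is
  the ball in $C(L)\times\RR^j$.
\end{proof}

The next definition collects the properties that we prove by induction
on the dimension. For a vector-valued function $c$ on the vertices of a
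cone we write $c^{[n]}=2^{-n}c(2^n\cdot)$, which is defined on $V_n$.

\begin{Def}\label{def:good}
  A sphere $L$ with $\dim C(L)=k$ is \emph{good} if it is equipped with
  a homeomorphism $\chi=\chi_L:C(L)\to\RR^k$, the \emph{characteristic
  map}, and with \emph{control points} $c=c_L:V_0\to\RR^k$, such that
  the operator \eqref{eq:S} on $C(L)$ has the following properties.
  \begin{itemize}
  \item[(P1)] $S1=1$, $Sc=c^{[1]}$ and $\chi(2x)=2\chi(x)$. If $B$ is
    interpolatory, then so is $S$, and $c=\chi$ on $V_0$.
  \item[(P2)] For each $\rho$, the differences $c(v)-\chi(x)$ with
    $\dist(v,x)\le\rho$ are bounded.
  \item[(P3)] For every $f:V_0\to\RR$ there is $F\in C^r(\RR^k)$ with
    $S^nf=F\circ c^{[n]}+o(2^{-n})$ on $C(L)$.
  \item[(P4)] In (P3), $|F|+\|\nabla F\|\le C\sup|f|$, with $C$
    independent of $f$.
  \item[(P5)] There is a homeomorphism
    $(x,s)\mapsto(\chi_{L,s}(x),s)$ of $C(L)\times I$ onto
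    $\RR^k\times I$ such that $\chi_{L,1}=\chi$, the map $\chi_{L,0}$ is
    positively homogeneous, and $\chi_{L,s}(2x)=2\chi_{L,s}(x)$. The
    maps $c$ and $\chi_{L,s}$ are equivariant for one orthogonal
    representation of $\Aut L$. On each $U_a\times I$, the homeomorphism
    differs from
    \begin{equation}\label{eq:famchart}
      (y,t,s)\mapsto(\chi_{L_a,s}(y),t,s)
    \end{equation}
    by a $C^1$ diffeomorphism.
  \end{itemize}
\end{Def}

\noindent
By (P2) we have $c^{[n]}=\chi+O(2^{-n})$, so the limit function in (P3)
is $F\circ\chi$. After rescaling, (P3) applies to data at any level $n$,
and (P4) becomes
\begin{equation}\label{eq:stab}
  |F|+2^{-n}\|\nabla F\|\le C\sup|f| .
\end{equation}
We transport $\chi_{L,s}$ and $c_L$ to isomorphic spheres, where they
are determined up to a common orthogonal map. If $L$ is not a core, we
always take the maps of its core times the identity of $\RR^j$.

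\begin{lem}\label{lem:susp}
  A sphere is good if its core is good.
\end{lem}

\begin{proof}
  We add one factor $\RR$ at a time and use Lemma~\ref{lem:product}.
  Properties (P1) and (P2) persist because $B$ reproduces affine data.
  Let $\varphi\in C^r(\RR)$ be the compactly supported limit function of
  $B$ for the unit impulse, and let $F_i$ belong to the data
  $f(\cdot,i)$. By \eqref{eq:B}, the function
  $F(\xi,t)=\sum_iF_i(\xi)\varphi(t-i)$ satisfies (P3) and (P4).

  In (P5), the representation is the product of that of the core and the
  signed permutations. If $a$ is a vertex of the core, compatibility
  with \eqref{eq:famchart} is inherited from the core. If $a$ belongs to
  a suspension pair, the two maps differ by an orthogonal map.
\end{proof}

\begin{lem}\label{lem:local}
  Let $L$ be good and $W\subset C(L)$ open. Suppose that on each compact
  subset of $W$ the data $f_n:V_n\cap W\to\RR$ satisfy $f_{n+1}=Sf_n$
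  for all large $n$. Then $f_n=F\circ c^{[n]}+o(2^{-n})$ on $W$ for some
  $F\in C^r(\chi(W))$.
\end{lem}

\begin{proof}
  Given $x\in W$, extend $f_{n_0}$ by zero, where $n_0$ is large. By
  locality, the refinements of these data agree with $f_n$ on a fixed
  neighborhood of $x$, and (P3) applies. The resulting functions $F$
  agree on overlaps, since $F\circ\chi$ is the limit of the $f_n$.
\end{proof}

\section{Taylor formula with characteristic maps}\label{sec:taylor}
Near an extraordinary edge there is no natural space of polynomials. The
scheme reproduces instead the span of $1$ and the components of $\chi$.
Following the method of \cite{cotronei19}, we expand in this space. For
a $C^1$ function $F$ and $\xi=\chi(x)$, the Taylor approximant of
$F\circ\chi$ at $x$ and its control points are
$$
T_x=F(\xi)+\langle\nabla F(\xi),\chi-\xi\rangle,\qquad
T_{x,n}=F(\xi)+\langle\nabla F(\xi),c^{[n]}-\xi\rangle .
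$$
By (P1) we have $ST_{x,n}=T_{x,n+1}$, and the limit function of these
data is $T_x$.

\begin{lem}\label{lem:taylor}
  Let $L$ be good, $W\subset C(L)$ open and $F\in C^1(\chi(W))$. Let
  $f_n:V_n\to\RR$ be any data with $f_n=F\circ c^{[n]}+o(2^{-n})$ on
  $W$, and let $F_n\circ\chi$ be the limit function of $f_n$. Then
  \begin{itemize}
  \item[(i)] $Sf_n=F\circ c^{[n+1]}+o(2^{-n})$ on $W$;
  \item[(ii)] $F_n\to F$ and $\nabla F_n\to\nabla F$ locally uniformly
    in $\chi(W)$.
  \end{itemize}
\end{lem}

\begin{proof}
  Let $x$ range over a compact subset of $W$. By (P2),
  $c^{[n]}(v)-\xi=O(2^{-n})$ whenever $\dist(v,x)\le5R\,2^{-n}$. As
  $\nabla F$ is uniformly continuous on compact sets, we have at these
  vertices, uniformly in $x$,
  \begin{equation}\label{eq:rem}
    F\circ c^{[n]}-T_{x,n}=o(2^{-n}),\qquad f_n-T_{x,n}=o(2^{-n}).
  \end{equation}
  For $x\in V_{n+1}$, locality and \eqref{eq:rem} at the levels $n$ and
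  $n+1$ give
  $$
  (Sf_n)(x)=T_{x,n+1}(x)+o(2^{-n})=F(c^{[n+1]}(x))+o(2^{-n}),
  $$
  which is (i).

  Near $x$, the limit function $F_n\circ\chi-T_x$ of $f_n-T_{x,n}$
  depends only on the values estimated in \eqref{eq:rem}. We replace all
  other values by zero and obtain from \eqref{eq:stab} that
  $$
  |F_n(\xi)-F(\xi)|+2^{-n}\|\nabla F_n(\xi)-\nabla F(\xi)\|=o(2^{-n}).
  $$
  This proves (ii).
\end{proof}

\section{Construction of the characteristic maps}\label{sec:char}
In this section $L$ is a core with $2\le k=\dim C(L)\le4$, and all
spheres of smaller dimension are assumed to be good. We write
$G=\Aut L$ and $\dot C=C(L)\setminus\{0\}$. By Lemma~\ref{lem:susp} the
spheres $L_a*S^0$ are good. Their characteristic maps and control
points, restricted to $U_a$, are
$$
\kappa_a=\chi_{L_a}\times\id,\qquad c_a=c_{L_a}\times\id,
$$
both with values in $\RR^{k-1}\times(0,\infty)$. We first find a
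self-similar chart on $C(L)$, which need not be a limit function. This
is the only step that requires $k\le4$.

\begin{lem}\label{lem:model}
  The maps \eqref{eq:famchart} form a $C^1$ atlas of $\dot C\times I$.
  There are an orthogonal representation of $G$ on $\RR^k$ and a $C^1$
  diffeomorphism $(x,s)\mapsto(\Psi_s(x),s)$ of $\dot C\times I$ onto
  $(\RR^k\setminus\{0\})\times I$ such that every $\Psi_s$ is
  equivariant, $\Psi_s(2x)=2\Psi_s(x)$, and $\Psi_0$ is positively
  homogeneous.
\end{lem}

\begin{proof}
  The sets $U_a$ and $U_b$, $a\ne b$, meet only if $ab$ is an edge. By
  (P5) for $L_a$ and $L_b$, both charts are then $C^1$ compatible with
  $(\chi_{L_{ab},s},x_a,x_b,s)$, where $L_{ab}$ is the link of the edge.
  Hence we have an atlas. In its charts $s$ is a coordinate, while
  doubling and the elements of $G$ are linear maps.

  On the fibre $s=0$ all positive dilations are linear in the charts.
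  The space $\Sigma$ of rays is therefore a $C^1$ manifold, with charts
  $\chi_{L_a,0}(y)/t$. It is homeomorphic to $S^{k-1}$, and $G$ acts on
  it by $C^1$ maps. By (T1) and (T2) there is an equivariant $C^1$
  diffeomorphism $\omega$ of $\Sigma$ onto the unit sphere of an
  orthogonal representation. Take a $C^1$ partition of unity
  $(\theta_a)$ on $\Sigma$ subordinate to the charts, and let $\lambda$
  be the average over $G$ of $\sum_a\theta_a([x])x_a$. This function is
  positive, invariant, homogeneous and $C^1$. Thus
  $\Psi_0(x)=\lambda(x)\,\omega([x])$ is an equivariant homogeneous
  diffeomorphism of the fibre onto $\RR^k\setminus\{0\}$.

  The quotient $M$ of $\dot C\times I$ by doubling is compact, and
  Lemma~\ref{lem:ehresmann} applies to it. As a topological space, $M$
  is $M_0\times I$, so the map $h$ is a homotopy of maps of $M_0$
  starting at the identity. Lift it to a homotopy $h_s$ of maps of
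  $\dot C$ with $h_0=\id$. By uniqueness of lifts, $h_s$ commutes with
  doubling and with $G$. It is bijective, because it covers a bijection
  and commutes with the deck transformations. The maps
  $\Psi_s=\Psi_0\circ h_s$ have the required properties.
\end{proof}

\noindent
Since $\Psi_s$ commutes with doubling, setting $\Psi_s(0)=0$ extends
this diffeomorphism to a homeomorphism of $C(L)\times I$ onto
$\RR^k\times I$. We now replace $\Psi=\Psi_1$ by a limit function.

\begin{lem}\label{lem:step}
  There is a choice of $R_L$ and $Q_L$ for which $L$ is good.
\end{lem}

\begin{proof}
  The links of the vertices $v\ne0$ of $C(L)$ have cores of smaller
  dimension. Hence $S^-=\sum_{v\ne0}Q_v$ is already defined, and it
  commutes with $G$. Let $R$ be the largest of the radii of these cores.
  At a point $w$ with $w_a>2R+1$, the row of $S^-$ is the corresponding
  row of the operator on $C(L_a)\times\RR$.

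  \medskip\noindent
  \emph{Step 1: sampling $\Psi$.}
  On compact subsets of $U_a\cap U_b$ and for large $n$, the data
  $c_b^{[n]}$ obey the refinement rule of $C(L_a)\times\RR$, by
  locality. Their limit is $\kappa_b$, so Lemma~\ref{lem:local} gives
  \begin{equation}\label{eq:overlap}
    c_b^{[n]}=\kappa_b\circ\kappa_a^{-1}\circ c_a^{[n]}+o(2^{-n})
    \quad\text{on }U_a\cap U_b .
  \end{equation}
  Let $\eta_a(x)$ be the numbers $\max\{x_a-|x|/2,0\}$, divided by their
  sum over $a$. With the $C^1$ maps $H_a=\Psi\circ\kappa_a^{-1}$ we
  define
  $$
  z(0)=0,\qquad z(v)=\sum_a\eta_a(v)\,H_a(c_a(v)),
  \quad v\in V_0\setminus\{0\}.
  $$
  The function $z$ is equivariant, and $z=\Psi$ on $V_0$ if $B$ is
  interpolatory. Since $\eta_a(2x)=\eta_a(x)$ and
  $H_a(2\xi)=2H_a(\xi)$, we have
  $z^{[n]}=\sum_b\eta_b\,H_b\circ c_b^{[n]}$. Therefore
  \eqref{eq:overlap} implies
  \begin{equation}\label{eq:z}
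    z^{[n]}=H_a\circ c_a^{[n]}+o(2^{-n})\quad\text{on }U_a .
  \end{equation}

  \medskip\noindent
  \emph{Step 2: the rule at the apex.}
  Let $N=2^m\ge8R$, with $m$ to be fixed in Step~3, and put
  $E=\{v\in V_0\setminus2V_0:|v|\le N\}$. As $m$ grows, $2^{-m}E$
  becomes dense in $\{|x|\le1\}$, whose image under $\Psi$ is a
  neighborhood of $0$. By \eqref{eq:z}, the vectors $z(v)$, $v\in E$,
  span $\RR^k$ for large $m$. For data $f$ we may thus define a discrete
  gradient $q(f)\in\RR^k$ as the minimizer of
  $$
  \sum_{v\in E}\bigl(f(v)-f(0)-\langle q,z(v)\rangle\bigr)^2 .
  $$
  It depends linearly and equivariantly on $f$. For $w\in V_1$ we set
  \begin{equation}\label{eq:rule}
    (Sf)(w)=
    \begin{cases}
      f(0)+\langle q(f),z^{[1]}(w)\rangle, & |w|\le N/2,\\
      (S^-f)(w), & |w|>N/2,
    \end{cases}
  \end{equation}
  except that $(Sf)(w)=f(w)$ for $w\in V_0$, $|w|\le N/2$, if $B$ is
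  interpolatory. Then $Q_L=S-S^-$ and $R_L=N$ meet the requirements of
  Section~\ref{sec:cones}, and $S$ is the operator \eqref{eq:S} on
  $C(L)$. The rows with $|w|>N/2$ are rows on the cones
  $C(L_a)\times\RR$. Hence $S1=1$, and $S$ is interpolatory if $B$ is.

  The control points are defined by
  $$
  c(v)=z(v)\ \text{ for }|v|\le N,\qquad
  c(v)=2\,(S^-c)(v/2)\ \text{ for }|v|>N .
  $$
  This is a recursion on $|v|$, because the second formula involves only
  vertices $u$ with $|u|\le|v|/2+2R<|v|$. The function $c$ is
  equivariant, and $q(\langle e,c\rangle)=e$ for $e\in\RR^k$. It follows
  that $Sc=c^{[1]}$. For the exceptional rows of the interpolatory case
  this uses $z=\Psi$ and $\Psi(2w)=2\Psi(w)$.

  \medskip\noindent
  \emph{Step 3: the characteristic map.}
  In the step from level $n$ to level $n+1$, the operators $S$ and $S^-$
  differ only where $|x|\le2^{m-n-1}$. By Lemma~\ref{lem:local}, all
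  data $f$ therefore have a limit function $f^\infty$ on $\dot C$, and
  \begin{equation}\label{eq:away}
    f^\infty\circ\kappa_a^{-1}\in C^r,\qquad
    S^nf=f^\infty\circ\kappa_a^{-1}\circ c_a^{[n]}+o(2^{-n})
    \quad\text{on }U_a .
  \end{equation}
  Let $\chi$ be the limit function of $c$, with $\chi(0)=0$. It is
  equivariant. From $S^nc=c^{[n]}$ we get $\chi(2x)=2\chi(x)$, so $\chi$
  is continuous at $0$ and (P1) holds.

  Now let $m\to\infty$, keeping in mind that $z$, $S^-$ and $R$ do not
  depend on $m$. We have $c^{[m]}=z^{[m]}$ for $|x|\le1$, and hence, for
  large $m$,
  $$
  c^{[m+1]}=z^{[m+1]}\ \text{ for }|x|\le\tfrac12,\qquad
  c^{[m+1]}=S^-z^{[m]}\ \text{ for }\tfrac12<|x|<\tfrac34 .
  $$
  By \eqref{eq:z} and Lemma~\ref{lem:taylor}(i),
  $$
  c^{[m+1]}=H_a\circ c_a^{[m+1]}+o(2^{-m})
  \quad\text{on }U_a\cap\{\tfrac14<|x|<\tfrac34\}.
  $$
  From level $m+1$ on, only $S^-$ acts in this region.
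  Lemma~\ref{lem:taylor}(ii) thus shows that $\chi\to\Psi$ in $C^1$ on
  the shell $\frac13\le|x|\le\frac23$, with respect to the charts
  $\kappa_a$.

  The derivative of $g=\chi\circ\Psi^{-1}$ is invariant under doubling,
  and the dyadic dilates of the shell cover $\dot C$. We can therefore
  fix $m$ such that
  $$
  \|Dg-\id\|\le\tfrac12\quad\text{on }\RR^k\setminus\{0\}.
  $$
  Since $g$ is continuous at $0$, the map $g-\id$ has Lipschitz constant
  at most $\frac12$. Consequently each $g_s=\id+s(g-\id)$, $s\in I$, is
  a homeomorphism of $\RR^k$ and a $C^1$ diffeomorphism of
  $\RR^k\setminus\{0\}$. It commutes with doubling and with $G$. So
  $\chi$ is a homeomorphism, and $\chi_{L,s}=g_s\circ\Psi_s$ satisfies
  (P5). Moreover, $\chi\circ\kappa_a^{-1}$ is $C^r$ by \eqref{eq:away}
  and has an invertible derivative, so it is a $C^r$ diffeomorphism onto
  its image.

  \medskip\noindent
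  \emph{Step 4: limit functions near the apex.}
  We claim that for all data $f$,
  \begin{equation}\label{eq:flat}
    S^nf=f(0)+\langle q(f),c^{[n]}\rangle
    \quad\text{for }|x|\le\tfrac14,\quad n\ge m+1 .
  \end{equation}
  Subtracting $f(0)+\langle q(f),c\rangle$, we may assume that $f(0)=0$
  and $q(f)=0$. Put $u_n(v)=(S^nf)(2^{-n}v)$ for $v\in V_0$. By
  \eqref{eq:rule} and induction, $u_n$ vanishes on $E\cup\{0\}$, and
  hence $q(u_n)=0$, for all $n\ge1$.

  Next, $u_{m+1}(v)=0$ for $|v|\le N$. If $B$ is not interpolatory, this
  is immediate from \eqref{eq:rule}. Otherwise it follows from
  $u_{n+1}(2v)=u_n(v)$, since every nonzero vertex with $|v|\le N$ lies
  in $2^iE$ for some $0\le i\le m$.

  If $u_n$ vanishes for $|v|\le\rho$, where $\rho\ge N$, then $u_{n+1}$
  vanishes for $|v|\le2\rho-4R$. Thus $u_n$ vanishes for
  $|v|\le2^{n-m-1}(N-4R)$ when $n\ge m+1$. This radius is at least
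  $2^{n-2}$, which proves \eqref{eq:flat}.

  \medskip\noindent
  \emph{Step 5: the remaining properties.}
  On bounded sets (P2) is trivial. For large $|x|$ choose $a$ and $n$
  with $x_a=|x|\in[2^n,2^{n+1})$, and put $x'=2^{-n}x$, $v'=2^{-n}v$.
  These points lie in a fixed compact subset of $U_a$, and
  $c_a^{[n]}(v')-\kappa_a(x')=O(2^{-n})$ by (P2) for $L_a*S^0$. Applying
  \eqref{eq:away} to $c$ we obtain
  $c(v)-\chi(x)=2^n\bigl(c^{[n]}(v')-\chi(x')\bigr)=O(1)$.

  For (P3) let $F=f^\infty\circ\chi^{-1}$, with $F(0)=f(0)$. Away from
  $0$ this function is $C^r$ by Step~3, and \eqref{eq:away}, applied to
  $f$ and to $c$, gives $S^nf=F\circ c^{[n]}+o(2^{-n})$ on $\dot C$. By
  \eqref{eq:flat} and (P2), $F$ is affine near $0$, and
  $S^nf=F\circ c^{[n]}$ for $|x|\le\frac18$ and large $n$.

  On a bounded set, $F$ depends linearly on finitely many values of $f$,
  which gives (P4) there. Near a point with large $x_a=|x|$, the limit
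  function is that of the same data on $C(L_a)\times\RR$. The bound
  therefore holds for $f^\infty\circ\kappa_a^{-1}$. It carries over to
  $F$, because the derivative of $\kappa_a\circ\chi^{-1}$ is invariant
  under doubling and hence bounded on the image of $\{x_a=|x|>0\}$.
\end{proof}

\begin{Rem}\label{rem:spectrum}
  By Step~4, the subdivision matrix on $\{|v|\le N\}$ has the simple
  eigenvalue $1$, the eigenvalue $\frac12$ with multiplicity $k$, and
  otherwise only the eigenvalue $0$. The components of $c$ span the
  eigenspace of $\frac12$. Thus $\chi$ is a characteristic map in the
  sense of \cite{reif95}, and Step~3 proves that it is regular and
  injective.
\end{Rem}

\section{Smoothness on arbitrary meshes}\label{sec:main}
It remains to pass from cones to meshes.

\begin{thm}\label{thm:exist}
  Let $d\le4$ and $r\ge1$. Let $B$ be a symmetric univariate scheme with
  finite mask which reproduces affine data and satisfies \eqref{eq:B}.
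  Then there is a stationary scheme in dimension $d$ which is
  $C^r$-regular on every $d$-mesh and which is the tensor product of $B$
  wherever the mesh is a sufficiently large piece of the regular grid.
  If $B$ is interpolatory, so is this scheme.
\end{thm}

\begin{proof}
  The empty sphere is good, and there is no core of dimension $0$.
  Lemmas~\ref{lem:susp} and \ref{lem:step} show by induction that
  $R_L$ and $Q_L$ can be chosen so that all spheres of dimension at most
  three are good.

  On a $d$-mesh $X$ we take the operator \eqref{eq:S} with one
  modification. Suppose that the row at $w$ does not sum to one, or that
  $B$ is interpolatory, $w\in V_0$ and the row does not copy $f(w)$.
  Then we replace it by the mean over the vertices of the face with
  center $w$. The result is a stationary scheme, interpolatory if $B$
  is. By Lemma~\ref{lem:product} and locality it is the tensor product
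  of $B$ in regular regions.

  The open stars of the vertices cover $X$. Identify such a star with
  $\{|x|<1\}\subset C(L)$. On each of its compact subsets, and from some
  level on, the rows of \eqref{eq:S} are those on $C(L)$, and by (P1)
  none of them is replaced. By Lemma~\ref{lem:local}, all data have
  limit functions, and these are $C^r$ in the chart $\chi_L$.

  Conversely, near any point of the star, $\chi_L$ is the limit function
  of the data $c_L^{[n]}$, extended by zero outside the star, provided
  $n$ is large. Hence the charts $\chi_L$ consist locally of limit
  functions. In particular their transition maps are $C^r$, and they
  define the structure required in Definition~\ref{def:regular}.
\end{proof}

\noindent
For example, tricubic B-spline subdivision extends to a scheme that is
$C^2$-regular on all hexahedral meshes. The Taylor estimate also shows
that there are many limit functions.

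\begin{cor}
  Let $B$ be interpolatory, let $X$ be a finite $d$-mesh, $d\le4$, and
  let $f$ be $C^1$ for the structure of Theorem~\ref{thm:exist}. Then
  the prediction errors $f|_{V_{n+1}}-S(f|_{V_n})$ are $o(2^{-n})$, and
  the limit functions of the samples $f|_{V_n}$ converge to $f$ in
  $C^1$.
\end{cor}

\begin{proof}
  Here $c^{[n]}=\chi$ on $V_n$, so Lemma~\ref{lem:taylor} applies to the
  samples in the open star of each vertex.
\end{proof}

The restriction on the dimension cannot be removed. It is known in
topology that suspending the map in (T3) gives a symmetry which is not
smoothable. A regular scheme, however, would smooth every symmetry of a
mesh.

\begin{thm}\label{thm:none}
  For every $d\ge5$ there is a finite $d$-mesh, homeomorphic to $S^d$,
  on which no stationary scheme is $C^1$-regular.
\end{thm}

\begin{proof}
  Let $L$ be the triangulation of $S^4$ and $\gamma$ the simplicial map
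  from (T3). Extend $\gamma$ to the join of $L$ with $d-4$ copies of
  $S^0$ by fixing the new vertices. Splitting each simplex into cubes
  gives a $d$-mesh $X$ with an automorphism $\gamma$ of finite order
  $p$. Its fixed point set $Z=K*S^0*\dots*S^0$ has dimension $d-2$.

  Let $x$ be one of the new vertices of the join. Its open star in the
  join is a cone on which $\gamma$ acts conically. Shrinking this cone
  gives a basis of neighborhoods $W_\varepsilon$ of $x$. The sets
  $W_\varepsilon\setminus Z$ are homotopy equivalent to
  $S^4\setminus K$, and the inclusions between them are homotopy
  equivalences.

  Suppose that a scheme is $C^1$-regular on $X$. It commutes with
  $\gamma$, so composition with $\gamma$ maps limit functions to limit
  functions. These are $C^1$ and provide charts, hence $\gamma$ is
  $C^1$. In a chart centered at $x$, put $A=D\gamma(0)$. The map
  $\frac1p\sum_{i=0}^{p-1}A^{-i}\circ\gamma^i$ has the identity as its
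  derivative at $0$ and conjugates $\gamma$ to $A$. In the resulting
  chart, $Z$ is a linear subspace of codimension two. So $x$ has
  arbitrarily small neighborhoods $W$ with
  $\pi_1(W\setminus Z)\cong\ZZ$.

  Choose $W_\delta\subset W\subset W_\varepsilon$. The isomorphism
  $\pi_1(W_\delta\setminus Z)\to\pi_1(W_\varepsilon\setminus Z)$ factors
  through $\ZZ$. Hence $\pi_1(S^4\setminus K)$ is cyclic, which
  contradicts (T3).
\end{proof}

\begin{Rem}
  The proof uses only that the refinement rules commute with $\gamma$.
  Theorem~\ref{thm:none} therefore also holds for level-dependent and
  nonlocal rules, as long as they are determined by the connectivity.
\end{Rem}

\section*{Conclusion}
Stationary schemes that are smooth on all meshes exist precisely in
dimensions up to four, and there they can have any finite order of
smoothness. In the volumetric case this gives regular and injective
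characteristic maps for all extraordinary edges and vertices.

The result is an existence theorem. It does not decide whether the
schemes of \cite{bajaj02,maccracken96,schaefer04} are smooth, and
boundaries are not treated. The weights may be negative. By
\eqref{eq:flat}, limit functions are affine in the characteristic chart
near the apex of the cone over a core, so no curvature can be prescribed
there. Finally, the proof gives no explicit bound for the radii $R_L$.
Whether one radius can serve for all hexahedral meshes remains open.

\end{document}
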